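\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rot}{rot}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}^2}
\newcommand{\wt}{\widetilde}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\title{On the realizability of mapping class groups of 3-manifolds by homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the closed orientable irreducible $3$-manifolds $M$ for which $\Homeo_+(M)\to\Mod(M)$ has a section over some finite index subgroup. Apart from three small exceptions, this happens exactly when the base of every Seifert piece is a sphere or a projective plane with holes and cone points. In all remaining cases, some subgroup $\Z^2$ already fails to lift.
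\end{abstract}
\maketitle

\section{introduction}

Throughout, $M$ is a closed, orientable, irreducible $3$-manifold and $\Mod(M):=\pi_0(\Homeo_+(M))$. A subgroup of $\Mod(M)$ is \emph{realized} if the projection
\[
pr_M:\Homeo_+(M)\to\Mod(M)
\]
has a section over it.

By a \emph{Seifert piece} we mean a Seifert fibered piece $P$ of the JSJ decomposition whose base orbifold $B$ has negative Euler characteristic. We allow $P=M$. Let $k$ be the total number of cone points and boundary components of $B$. Let $\overline B$ be the closed surface obtained by capping the boundary and forgetting the cone points. We call $P$ \emph{small} in the following four cases, and \emph{large} otherwise.
\begin{itemize}
\item[(a)] $\overline B$ is a sphere or a projective plane, and $k$ is arbitrary.
\item[(b)] $\overline B$ is a torus and $k=1$.
\item[(c)] $\overline B$ is the non-orientable surface of genus $3$ and $k=0$.
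\item[(d)] $\overline B$ is a Klein bottle, $k=1$ and $\partial B\ne\emptyset$.
\end{itemize}

\begin{thm}\label{main}
Some finite index subgroup of $\Mod(M)$ is realized if and only if $M$ has no large Seifert piece. If $M$ has a large Seifert piece, then there is a subgroup $H\cong\Z^2$ of $\Mod(M)$ such that no finite index subgroup of $H$ is realized.
\end{thm}

Mann--Tshishiku \cite[Section 1]{MT} ask which groups of mapping classes can be realized in dimension three and higher. Theorem \ref{main} settles the finite index form of this question for homeomorphisms of irreducible $3$-manifolds. It does not treat reducible manifolds. When all pieces are small, it does not decide whether the whole group is realized, or whether the section can be made smooth.

\begin{cor}\label{bundle}
Let $M$ be an orientable circle bundle over a closed orientable surface of genus $g\ge2$, with any Euler number. Then $pr_M$ has no section over any finite index subgroup. Moreover, there is an $M$-bundle over the torus that has no flat structure with holonomy in $\Homeo_+(M)$, even after passing to a finite cover of the torus.
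\end{cor}

\para{Historic remark}
For closed surfaces, Markovic \cite{Mar} and Markovic--Saric \cite{MS} proved that the whole mapping class group is not realized, and Chen \cite{Ch} proved this for braid groups on at least six strands. In dimension three, most work concerns finite subgroups; see Zimmermann \cite{Zi}, Bregman--Tshishiku \cite{BT} and the survey \cite{survey}. Chen--Tshishiku \cite{CT} used finite groups of sphere twists to obstruct smooth sections for reducible manifolds. For a circle bundle $M\to S_g$, al Beaini--Chen--Tshishiku \cite{ABCT} showed that $\Homeo(M)\to\Mod(S_g)$ does not split for certain genera and Euler numbers. Obstructions from finite groups say nothing about torsion-free subgroups of finite index.

In the positive direction, $\Mod(S_g)$ acts on the unit tangent bundle of $S_g$ through its action on triples of points at infinity; see Gromov \cite{Gr} and Souto \cite{So}. So for this bundle the obstruction in Corollary \ref{bundle} has to involve mapping classes that are invisible on the base.

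\para{Idea of the proof}
In a large piece we find two commuting mapping classes. One is a twist $\tau$ in the fibre direction, given by a cohomology class $\alpha$ of the base. The other, $f$, stretches curves in the base. Every representative of $f$ has orbits along which $\alpha$ grows at different rates. But if a representative of $\tau$ commutes with it, then it carries orbits to orbits, and this forces all the rates to agree. For small pieces the main step is a version of Gromov's action that is the identity near the boundary, and so extends over any Dehn filling.

\para{Connection with Chen's work \cite{Ch}}
We share with Chen's paper the general idea of drawing a contradiction from commuting elements. She attaches to one mapping class some data that every realization must have, namely the fixed points of a rotation. Commuting elements have to preserve these data, and this leads to incompatible conclusions. We have no torsion, and the nearest analogues of the fixed points are orbits of $f$ with a forced drift. The estimate comparing the drifts is a Heisenberg distortion argument, in the spirit of Polterovich \cite{Po} and Franks--Handel \cite{FH}. The central boundary twist, which Chen removes by Markovic's minimal decomposition, returns in the positive part, where it splits off in genus zero. Proposition \ref{triples} shows that her obstruction for pure subgroups could not survive multiplication by a circle: the pure braid groups act on (holed disc)$\times S^1$, inducing the standard action on the fundamental group of the base.

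\para{Structure of the paper}
Section 2 contains the commutator estimate and the two-dimensional input. In Section 3 we prove Theorem \ref{main} and Corollary \ref{bundle}, assuming the existence of certain height functions on the universal cover. These functions are built in Section 4.

\section{a local argument}

We begin with the constraint that comes from commutation.

\begin{lem}\label{estimate}
Let $F,V,z$ be bijections of a set $X$. Assume that $z$ commutes with $F$ and $V$, and that $VF=z^\kappa FV$ for some $\kappa\in\Z$. Let $u,h:X\to\R$ be functions such that
\begin{equation}\label{four}
u(Fx)-u(x),\quad u(Vx)-u(x)-h(x),\quad h(Vx)-h(x),\quad u(z^jx)-u(x)-j
\end{equation}
have absolute value at most $C$ for all $x\in X$ and $j\in\Z$. Then
\[
|h(F^nx)-h(x)-\kappa n|\le 7C\sqrt n\qquad\text{for all }x\in X,\ n\ge1.
\]
\end{lem}
\begin{proof}
Summing the bounds gives $|u(V^mx)-u(x)-mh(x)|\le Cm^2$ and $|u(F^nx)-u(x)|\le Cn$. Evaluate $u$ on both sides of $V^mF^nx=z^{\kappa mn}F^nV^mx$. We get
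\[
m\,|h(F^nx)-h(x)-\kappa n|\le 2Cm^2+2Cn+C.
\]
Now take $m=\lceil\sqrt n\,\rceil$.
\end{proof}

Fix a Seifert piece $P$. Give its base $B$ a hyperbolic structure with geodesic boundary. Let $\wt B\subset\Hy$ be the universal cover, $\Delta$ its deck group, and $\Delta^+$ the orientation-preserving subgroup. Write $\pi_P=\pi_1(P)$ and let $z$ be the class of a regular fibre, so $\Delta=\pi_P/\langle z\rangle$. The preimage $\pi^+$ of $\Delta^+$ is the centralizer of $z$.

Let $w$ be the orientation character of the underlying surface $|B|$, and put
\[
A(P):=H^1(|B|,\partial|B|;\Z^w)\cong H_1(|B|;\Z).
\]
Its elements are the homotopy classes of ways to rotate the fibres continuously, with no rotation near $\partial P$. Thus $\alpha\in A(P)$ defines a \emph{fibre twist} $\tau_\alpha$ supported in $P$. It also defines a homomorphism $\alpha:\Delta^+\to\Z$ that kills peripheral and torsion elements. A lift of $\tau_\alpha$ covering the identity of $\wt B$ acts on $\pi^+$ by $g\mapsto gz^{\alpha(g)}$.

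The Dehn twist $t_c$ about a two-sided curve $c\subset B$ is covered by a Dehn twist along the torus over $c$. If $f$ is a product of such twists and covers $\psi$, then $f\tau_\alpha f^{-1}$ is isotopic to $\tau_{\psi_*\alpha}$. If $c$ separates, then with coefficients in $\Z^w$ it is homologous to a union of boundary curves. In that case $\alpha(c)=0$ for every $\alpha$, and $t_c$ acts trivially on $A(P)$.

Now fix $\alpha$ and a point $y_0\in\wt B$. Let $e$ be a closed geodesic in the interior of $B$ with $\alpha(e)=0$, meaning that $\alpha$ vanishes on the stabilizers in $\Delta^+$ of its lifts. The \emph{level} of a lift $\wt e\subset \wt B$ is $\alpha(g)$, where $g\in\Delta^+$ is chosen with $gy_0$ within a fixed large distance of $\wt e$. It is well defined up to a uniformly bounded error. For $\gamma\in\Delta^+$ of infinite order with $\alpha(\gamma)=0$, the \emph{width} $W(\gamma)$ is the largest difference between the levels of two lifts of $e$ that cross the axis of $\gamma$. Conjugating $\gamma$ changes the width by a bounded amount.

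\begin{thm}\label{local}
If $P$ is large, then there are $\alpha$, $e$, $\gamma$ as above and a product of Dehn twists $\psi$ acting trivially on $A(P)$ such that $W(\psi^n\gamma)$ is not $O(\sqrt n)$.
\end{thm}
\begin{proof}
In every large case $B$ contains a two-sided non-separating curve $a$. We take $\alpha$ dual to a curve $b$ that meets $a$ once, so that $\alpha(a)=\pm1$.

Suppose first that $B$ is a Klein bottle with one cone point, and take $b$ one-sided. The class of $a$ has order $2$ in $A(P)$, so $\psi=t_a^2$ acts trivially on $A(P)$. Take $e=b$ and $\gamma=b^2$. Conjugation by $b$ negates $\alpha$, so $\alpha(b^2)=0$. The axis of $\psi^n\gamma$ follows a lift of $a$ for at least $2n-O(1)$ periods. It therefore crosses lifts of $e$ whose levels differ by at least $2n-O(1)$.

In the other large cases, we claim that $a$ can be chosen to cross essentially a two-sided separating curve $d$ that does not bound a M\"obius band. This is clear if $B$ is the closed orientable surface of genus $2$. Otherwise $B$ is obtained from a torus or a Klein bottle by replacing two disjoint discs with orbifolds that are not discs. Choose $a$ missing both discs, and join the discs by an arc that crosses $a$ once. Let $d$ bound a neighbourhood of the arc and the two discs.

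Let $\Delta'<\Delta^+$ be torsion-free, normal and of finite index in $\Delta$. Choose crossing lifts $\wt a$ and $\wt d$, and a non-trivial $g\in\Delta'$ with axis $\wt a$. Then $\alpha(g)\neq0$. The geodesics $t_a^N(d)$ accumulate on $a$. So for large $N$, some lift of $d':=t_a^N(d)$ crosses both $\wt d$ and $g\wt d$. The curve $d'$ also separates.

Let $S=\wt B/(\Delta'\cap\ker\alpha)$. Since $\alpha(d)=\alpha(d')=0$, the preimages of $d$ and $d'$ in $S$ are locally finite unions of simple closed curves. Choose $K$ so that $t_d^K$ and $t_{d'}^K$ lift to multitwists $s$ and $s'$ of $S$ whose exponents all have absolute value at least $3$. (Parallel lifts occur only when $d$ bounds a disc with two cone points of order $2$. They then twist in the same direction, and we count them as one curve.) Put $\psi=t_d^Kt_{d'}^K$. It acts trivially on $A(P)$.

Let $\mathcal G$ be the bipartite graph whose vertices are the lifts of $d$ and $d'$ to $S$, with an edge between curves that intersect essentially. Let $d_0$ be the image of $\wt d$. Define $c_0=d_0$, and obtain $c_r$ from $c_{r-1}$ by applying $s'$ if $r$ is odd and $s$ if $r$ is even. We claim that
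\begin{quote}
$c_r$ intersects every vertex at distance $r+1$ from $d_0$, and none at a greater distance.
\end{quote}
We use the following inequality of Ivanov \cite[Lemma 4.2]{Iv}. For a multitwist $t=\prod t_x^{n_x}$ and curves $c,c'$,
\[
\sum_x(|n_x|-2)\,i(c,x)i(x,c')-i(c,c')\ \le\ i(tc,c')\ \le\ \sum_x|n_x|\,i(c,x)i(x,c')+i(c,c').
\]
Only finitely many curves are involved, so it applies in $S$. The claim holds for $r=0$. For the inductive step take $c=c_{r-1}$, and let $c'$ be a vertex at distance at least $r+1$. Then $i(c,c')=0$. If the distance is $r+1$, then $c'$ has a neighbour $x$ at distance $r$. This $x$ meets $c$ and belongs to the multitwist being applied, so the lower bound is positive. If the distance is greater, then no $x$ meets both $c$ and $c'$, so the upper bound is zero. This proves the claim.

For $j\ge1$, the vertices $g^jd_0$ and $g^{-j}d_0$ lie at the same even distance $2n+2\le 2j$ from $d_0$. Each has a neighbour at distance $2n+1$. These two neighbours are lifts of $d'$ whose levels differ by at least $2j-O(1)$, and both meet $c_{2n}=(ss')^nd_0$. Take $e=d'$, and let $\gamma$ represent $d_0$. Then for every $j$ there is $n<j$ with $W(\psi^n\gamma)\ge2j-O(1)$.
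\end{proof}

\section{general case}

\subsection{Large pieces}
Lift a Riemannian metric to the universal cover $\wt M$, and let $\wt P\subset\wt M$ be the lift of $P$ with stabilizer $\pi_P$. Fix $x_0\in\wt P$. A function on $\wt M$ is \emph{coarsely Lipschitz} if its oscillation on unit balls is bounded.

\begin{thm}\label{key}
Let $\alpha\in A(P)$, and let $\psi$ be a product of Dehn twists of $B$ acting trivially on $A(P)$. Then there exist
\begin{itemize}
\item a homeomorphism $f_0$ of $M$, supported in $P$, that covers a positive power of $\psi$ and commutes with $\tau_\alpha$ up to isotopy;
\item lifts $F_0$ of $f_0$ and $V_0$ of $\tau_\alpha$ that preserve $\wt P$ and commute with $z$, with $V_0$ covering the identity of $\wt B$;
\item coarsely Lipschitz functions $u,h:\wt M\to\R$, with $h(gx_0)=\alpha(g)+O(1)$ for $g\in\pi^+$,
\end{itemize}
such that the four quantities \eqref{four} are bounded for $F=F_0$ and $V=V_0$.
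\end{thm}

The proof is given in Section 4.

\begin{prop}\label{negative}
If $M$ has a large Seifert piece $P$, then $\Mod(M)$ has a subgroup $H\cong\Z^2$ none of whose finite index subgroups is realized.
\end{prop}
\begin{proof}
Take $\alpha,e,\gamma,\psi$ from Theorem \ref{local}, and apply Theorem \ref{key}. Let $H$ be generated by the classes of $f_0$ and $\tau_\alpha$. The first has infinite order in $\Out(\Delta)$. The second is trivial there and has infinite order in $\Out(\pi_P)$. So $H\cong\Z^2$.

Suppose that a finite index subgroup of $H$ is realized. Then for some $N\geq1$ there are commuting homeomorphisms isotopic to $f_0^N$ and $\tau_\alpha^N$. Lifting the isotopies gives lifts $F$ and $V$ at bounded distance from $F_0^N$ and $V_0^N$. Both commute with $z$.

The commutator $VFV^{-1}F^{-1}$ is a deck transformation. It normalizes $\pi_P$ and acts trivially on $\Delta$. Since $\pi_P$ is its own normalizer and $\Delta$ has trivial centre, the commutator is $z^\kappa$ for some $\kappa$. The functions $u$ and $h$ are coarsely Lipschitz, so Lemma \ref{estimate} applies to $F,V,u$ and $Nh$. Hence
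\begin{equation}\label{drift}
h(F^nx)=h(x)+\kappa n/N+O(\sqrt n)\qquad\text{uniformly for }x\in\wt M.
\end{equation}

Lift $\gamma$ to $\hat\gamma\in\pi^+$. Let $L$ be the union of the $\langle\hat\gamma\rangle$-translates of a path from $x_0$ to $\hat\gamma x_0$. Since $\alpha(\gamma)=0$, the function $h$ is bounded on $L$. By \eqref{drift}, its oscillation on $F^nL$ is $O(\sqrt n)$. The set $F^nL$ is connected and invariant under $\gamma_n:=F^n\hat\gamma F^{-n}$. The image of $\gamma_n$ in $\Delta$ is conjugate to $\psi^{pn}\gamma$, for a fixed $p\ge1$.

Let $\wt e$ be a lift of $e$ that crosses the axis of this image, and let $Y\subset\wt P$ be the plane over $\wt e$. Then $Y$ separates $\wt M$. The $\langle\gamma_n\rangle$-orbit of any point of $\wt P$ meets both sides of $Y$. The same holds for a point outside $\wt P$, because it lies on the same side as the boundary plane of $\wt P$ in front of it. Therefore $F^nL$ meets $Y$. On $Y$, the function $h$ equals the level of $\wt e$ up to a bounded error. We conclude that $W(\psi^{pn}\gamma)=O(\sqrt n)$.

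The same argument applies to $\psi\gamma,\dots,\psi^{p-1}\gamma$. So $W(\psi^n\gamma)=O(\sqrt n)$, contrary to Theorem \ref{local}.
\end{proof}

\subsection{Small pieces}
For a compact surface $\Sigma$, write $\Mod(\Sigma,\partial)$ for its mapping class group relative to the boundary and $UT\Sigma$ for its unit tangent bundle.

\begin{prop}\label{triples}
Let $\Sigma$ be a compact connected surface, possibly non-orientable, with $\partial\Sigma\ne\emptyset$ and $\chi(\Sigma)<0$. Then $\Mod(\Sigma,\partial)$ acts on $UT\Sigma$ by homeomorphisms that are the identity near the boundary, and the induced outer action on $\pi_1(UT\Sigma)/\langle\text{fibre}\rangle=\pi_1(\Sigma)$ is the usual one.
\end{prop}
\begin{proof}
Give $\Sigma$ a hyperbolic metric with geodesic boundary, and let $\Lambda$ be its deck group. Call the components of the complement of the limit set in $\partial\Hy$ the \emph{gaps}. Perpendicular rays identify each gap with a boundary geodesic of $\wt\Sigma$, so each gap is isometric to $\R$. A lift of a homeomorphism fixing $\partial\Sigma$ extends to the limit set, and so defines a homeomorphism of $\partial\Hy$. This depends only on the lift and the class in $\Mod(\Sigma,\partial)$. On each gap it agrees with an element of $\Lambda$.

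Let $X$ be the space of triples of distinct points of $\partial\Hy$ with one point distinguished. We identify $X$ with $UT\Hy$ by dropping a perpendicular from the distinguished point to the geodesic joining the other two. As in \cite{Gr}, the group $\Mod(\Sigma,\partial)$ acts on $X/\Lambda$, which is homeomorphic to the interior of $UT\Sigma$. The induced outer action on $\Lambda$ is the usual one. It remains to make the action compactly supported.

For a triple, let $\delta\in(0,\infty]$ be the least distance between two of its points that lie in a common gap. This function is invariant. The set $\{\delta\ge1/2\}$ has relatively compact image in $X/\Lambda$. Indeed, a sequence leaving every compact set has a subsequence whose base points, after translation, converge to a point of a gap. Two points of the triple then converge to that point, so $\delta\to0$.

Fix a gap $\ell=\R$, with stabilizer $\langle t\rangle<\Lambda$. Each mapping class has a unique lift that fixes $\ell$ pointwise. These lifts form an action commuting with $t$. The space
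\[
E=\{(s,y): s\in\ell,\ y\in\partial\Hy-(s-2,s+3)\}/\langle t\rangle
\]
is an annulus. Write $E=S^1\times[0,1]$,\ where the intervals are the fibres of $(s,y)\mapsto s$. The group acts on $E$, preserves each interval, and fixes a neighbourhood of $\partial E$.

The triples $\{s,s+\delta,y\}$ with $(s,y)\in E$ and $0<\delta\le1$ form three disjoint copies of $E\times(0,1]$ in $X/\Lambda$, one for each choice of distinguished point. On each copy the action is the product action. Any other triple with two points of $\ell$ at distance at most $1$ lies entirely in $\ell$, and is fixed.

We change the action on the levels $E\times\{\delta\}$. For $1/2<\delta\le1$, conjugate it into $S^1\times[0,2\delta-1]$ by rescaling the intervals, and extend by the identity. For $\delta\le1/2$, use the trivial action. This is again an action by homeomorphisms, and it agrees with the old one at $\delta=1$. Doing this for each boundary component gives a compactly supported action with the same effect on the fundamental group.
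\end{proof}

We need the following description of $\Mod(M)$. It follows from work of Waldhausen \cite{Wa} and Johannson \cite[\S\S25, 27]{Jo}, together with \cite{Sc,BO} for small Seifert manifolds; see also McCullough \cite{Mc91}. Let $\mathcal D<\Mod(M)$ be the finitely generated abelian group of Dehn twists along JSJ tori.

\begin{thm}\label{structure}
Suppose that $M$ is non-geometric, or Seifert fibered with hyperbolic base. Let $\Mod^0(M)$ be generated by $\mathcal D$ and the classes of homeomorphisms supported in a single Seifert piece.
\begin{enumerate}
\item $\Mod^0(M)$ has finite index in $\Mod(M)$.
\item Restriction to the pieces gives a homomorphism $R:\Mod^0(M)\to\prod_P\Out(\pi_P)$ with kernel $\mathcal D$.
\item Let $R_P$ be the image in $\Out(\pi_P)$. The image of $R_P$ in $\Out(\Delta)$ is commensurable with the mapping class group of $\overline B$ with $k$ punctures. The kernel of $R_P\to\Out(\Delta)$ is commensurable with the image of $A(P)$, which has rank $\dim H^1(\overline B;\Q^w)$.
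\end{enumerate}
\end{thm}

\begin{lem}\label{pieces}
Let $P$ be a small piece. There is a group $G_P$ of homeomorphisms supported in the interior of $P$ that maps onto a finite index subgroup of $R_P$. In cases (a), (b) and (c) this map is injective. In case (d) its kernel is infinite cyclic, generated by an element isotopic to the Dehn twist along $\partial P$ in the fibre direction.
\end{lem}
\begin{proof}
(a) Let $\Sigma$ be $B$ with open discs around the cone points removed. It has $k$ boundary components and $\chi(\Sigma)<0$. There is only one circle bundle over $\Sigma$ with orientable total space, so the part of $P$ over $\Sigma$ is $UT\Sigma$. Extend the action of Proposition \ref{triples} by the identity.

Here $H^1(\overline B;\Q^w)=0$. By Theorem \ref{structure}(3), it is enough to find a complement in $\Mod(\Sigma,\partial)$ to the subgroup $\Z^k$ of boundary twists. Suppose that $\Sigma$ is planar. Given a boundary component, cap off all the others except two. This gives a homomorphism to the mapping class group $\Z^3$ of a pair of pants. Keep the coordinate that belongs to the given component. Together, these $k$ coordinates form a retraction onto $\Z^k$, and we let $G_P$ be its kernel. If $\overline B$ is a projective plane, first lift to the orientation cover of $\Sigma$, which is planar, and use one lift of each boundary component.

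(b), (c) In these cases $B$ contains a one-holed torus $\Sigma$, and the part of $P$ over it is $\Sigma\times S^1$. Let $\Phi<\SL_2(\Z)$ be a free subgroup of finite index. The group $\Z^2\rtimes\Phi$ acts on $T^2\times S^1$ by
\[
(x,t)\mapsto(x,t+m\cdot x)\quad(m\in\Z^2),\qquad (x,t)\mapsto(Ax,t)\quad(A\in\Phi).
\]
Replace $0\in T^2$ by its circle of directions. We obtain an action on $\Sigma\times S^1$ in which $\Z^2$ acts trivially on the boundary. Attach a collar, and let $\Z^2$ act trivially on it. Extend each free generator of $\Phi$ over the collar by an isotopy to the identity. The relations of $\Z^2\rtimes\Phi$ still hold, and we take this group as $G_P$.

The mapping class groups of the once-punctured torus and of the non-orientable surface of genus $3$ are both commensurable with $\SL_2(\Z)$, through their action on rational homology \cite{BC}. In both cases $H^1(\overline B;\Q^w)$ has dimension $2$, and is spanned by classes supported in $\Sigma$. So $G_P$ maps isomorphically onto a finite index subgroup of $R_P$.

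(d) Consider the quotient of $\R^3$ by the identifications
\[
(x,y,t)\sim(x+1,y,t)\sim(x,y,t+1)\sim(-x,y+1,-t).
\]
It is an orientable circle bundle over the Klein bottle. We obtain $P$ by removing the fibres over a small disc around $(0,0)$. Let $\tau$ be the map $(x,y,t)\mapsto(x,y,t+x)$, cut off near this disc so that it is the identity near $\partial P$. Let $f(x,y,t)=(x+3y-1,y,t)$ for $y\in[1/3,2/3]$, and let $f$ be the identity elsewhere.

The commutator $c=[\tau,f]$ is $(x,y,t)\mapsto(x,y,t+3y-1)$ on the same band, and the identity elsewhere. It commutes with $f$ and $\tau$. It is the fibre twist dual to the curve $a=\{y=1/2\}$. Since $2[a]=\pm[\partial B]$ in $H_1(B;\Z)$, the element $c^2$ is isotopic to the fibre twist along $\partial P$, up to sign.

The mapping class group of the once-punctured Klein bottle is virtually generated by $t_a$ \cite{Ko}, and $H^1(\overline B;\Q^w)$ has dimension $1$. So the Heisenberg group $G_P=\langle f^2,\tau\rangle$ maps onto a finite index subgroup $\Z^2$ of $R_P$, with kernel $\langle c^2\rangle$.
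\end{proof}

\subsection{The proof of Theorem \ref{main}}
\begin{proof}
By Proposition \ref{negative}, we may assume that $M$ has no large piece, and we must realize a finite index subgroup.

Suppose first that $M$ is geometric but not Seifert fibered with hyperbolic base. If $M$ is spherical, hyperbolic or modelled on Sol, then $\Mod(M)$ is finite \cite{Mc02,GMT,Mc91}. If $M=T^3$, then $\Mod(M)=\SL_3(\Z)$ acts linearly. For the other flat manifolds and for Nil manifolds, $\Mod(M)$ is finite or is commensurable, up to finite kernel, with $\GL_2(\Z)$ \cite{Mc91}. It is then virtually free, and free subgroups are always realized.

In the remaining cases we use Theorem \ref{structure}. Choose collars $T\times[0,1]$ of the JSJ tori, disjoint from the supports of the groups $G_P$. The maps $(x,s)\mapsto(x+sv,s)$, for $v\in H_1(T;\Z)$, generate a free abelian group $\mathcal T$ of homeomorphisms. It maps onto $\mathcal D$ and commutes with every $G_P$. Let $Z$ be the product, over the pieces of type (d), of the cyclic kernels from Lemma \ref{pieces}.

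We check that $Z\to\mathcal D$ is injective. Suppose that $\prod c_P^{2m_P}$ is trivial in $\Mod(M)$. Let $P$ have type (d), let $T=\partial P$, and let $Q$ be the JSJ piece on the other side of $T$. On the amalgam of $\pi_1(P)$ and $\pi_1(Q)$ along $\pi_1(T)$, our product acts as the identity on $\pi_1(P)$ and as conjugation by some $v\in\pi_1(T)$ on $\pi_1(Q)$. Up to signs, $v$ is $m_P$ times the fibre of $P$, plus $m_Q$ times the fibre of $Q$ if $Q$ also has type (d). This automorphism is the restriction of an inner automorphism of $\pi_1(M)$. The centralizer of $\pi_1(P)$ is trivial, since $B$ is non-orientable. So $v$ is central in $\pi_1(Q)$. The centre of $\pi_1(Q)$ is trivial or is generated by a fibre of $Q$, and no fibre of $Q$ is parallel to the fibre of $P$. Hence $m_P=0$.

We can therefore choose $\mathcal T'<\mathcal T$ so that $\mathcal T'\times Z$ maps isomorphically onto a finite index subgroup of $\mathcal D$. Put
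\[
G=\mathcal T'\times\prod_PG_P<\Homeo_+(M).
\]
An element of $G$ that is trivial in $\Mod(M)$ is killed by $R$. It therefore lies in $\mathcal T'\times Z$, and so is the identity. The image of $G$ contains a finite index subgroup of $\ker R$ and maps onto a finite index subgroup of the image of $R$. Thus $pr_M$ maps $G$ isomorphically onto a finite index subgroup of $\Mod(M)$.
\end{proof}

\subsection{Application to circle bundles}
\begin{proof}[Proof of Corollary \ref{bundle}]
The manifold $M$ is itself a large piece, so the first statement follows from Theorem \ref{main}. The two generators of $H$ have representatives whose commutator is isotopic to the identity. Such an isotopy defines an $M$-bundle over the torus with monodromy group $H$. A flat structure over a finite cover would realize a finite index subgroup of $H$.
\end{proof}

\section{the proof of theorem \ref{key}}

We use the geometric decomposition of $M$; see \cite[Section 1.9]{AFW}. It cuts $\wt M$ along planes into regions. Each region covers a cusped hyperbolic piece or a Seifert piece with hyperbolic base, and the fibres on the two sides of a plane are never parallel. For a boundary plane $\Pi$ of $\wt P$, let $\wt Q_\Pi$ be the region on its other side. If $\wt Q_\Pi$ is Seifert, let $z_\Pi\in\pi^+$ be its fibre.

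The function $u$ will come from a quasimorphism that kills the elements $z_\Pi$. Quasimorphisms of this kind were used by Hagen--Russell--Sisto--Spriano \cite{HRSS} to build projections for graph manifolds. We need one that is also invariant under $f_0$.

For $\gamma,\gamma'\in\Delta^+$, put
\[
\omega(\gamma,\gamma')=\rot(\wt\gamma\wt\gamma')-\rot(\wt\gamma)-\rot(\wt\gamma').
\]
Here $\wt\gamma$ and $\wt\gamma'$ are lifts to the universal cover of $\partial\Hy$, and $\rot$ is the translation number. This bounded rational cocycle represents the Euler class up to sign, and it vanishes on cyclic subgroups. An automorphism of $\Delta^+$ induced by a homeomorphism of $B$ preserves or negates $\omega$, according to its effect on the orientation of $\wt B$.

\begin{lem}\label{quasi}
There are $r\in\Q$ and $q:\pi^+\to\Q$ with the following properties.
\begin{enumerate}
\item $q(z)=1$, and $q(gg')-q(g)-q(g')=r\,\omega(\bar g,\bar g')$, where the bars denote images in $\Delta^+$.
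\item $q(z_\Pi)=0$ whenever $\wt Q_\Pi$ is Seifert.
\item $q(\sigma g\sigma^{-1})=-q(g)$ for $\sigma\in\pi_P-\pi^+$.
\end{enumerate}
\end{lem}
\begin{proof}
The class of $\omega$ spans $H^2(\Delta^+;\Q)$. So the class of the central extension $\pi^+\to\Delta^+$ is a rational multiple of it, and this gives a function with property (1). Any such function is a homogeneous quasimorphism. It is therefore invariant under conjugation in $\pi^+$ and additive on abelian subgroups.

If $B$ has boundary, then $H^2(\Delta^+;\Q)=0$ and every $r$ occurs. Choose a lift $c_i\in\pi^+$ of each oriented boundary curve of $B^+=\wt B/\Delta^+$. The relative Euler number of $B^+$ is $\pm\chi(B^+)\ne0$, so by varying $r$ we can give $\sum q(c_i)$ any rational value. By adding a homomorphism $\Delta^+\to\Q$, we can change the numbers $q(c_i)$ in any way that preserves their sum. So these numbers can be prescribed arbitrarily. Each $z_\Pi$ is conjugate to some $c_i^mz^l$ with $m\ne0$, so we can arrange (2).

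If $\pi^+\ne\pi_P$, choose $\sigma\in\pi_P-\pi^+$ and replace $q(g)$ by $\frac12(q(g)-q(\sigma g\sigma^{-1}))$. This preserves (1) and (2), and gives (3).
\end{proof}

\begin{lem}\label{invariant}
There is a fibre-preserving homeomorphism $f_0$, supported in $P$, that covers a positive power of $\psi$ and commutes with $\tau_\alpha$ up to isotopy. It has a lift $F_0$ that preserves $\wt P$, commutes with $z$, and satisfies $q(F_0gF_0^{-1})=q(g)$ for all $g\in\pi^+$.
\end{lem}
\begin{proof}
Let $f$ be a product of Dehn twists along vertical tori that covers $\psi$. Choose a lift that preserves $\wt P$ and commutes with $z$, and let $\phi$ be the induced automorphism of $\pi^+$. The lift preserves the orientation of $\wt B$, so $\phi$ preserves $\omega$. Hence $\beta=q\circ\phi-q$ is a homomorphism $\Delta^+\to\Q$.

On each boundary plane the lift agrees with an element of $\pi^+$, so $\beta$ kills peripheral elements. By Lemma \ref{quasi}(3), conjugation by an orientation-reversing element negates $\beta$. Therefore $N\beta$ is defined by an element of $A(P)$ for some $N\ge1$. Since $\psi$ acts trivially on $A(P)$, we have $\beta\circ\phi=\beta$, and so $q\circ\phi^N=q+N\beta$. The homeomorphism $f_0=\tau_{-N\beta}f^N$ has a lift that preserves $q$. It commutes with $\tau_\alpha$ up to isotopy, again because $\psi$ acts trivially on $A(P)$.
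\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Take $f_0$ and $F_0$ from Lemma \ref{invariant}. Let $V_0$ be the lift of $\tau_\alpha$ that covers the identity of $\wt B$. We write $\approx$ for equality up to an error that is bounded independently of $x$, $j$ and $\Pi$.

For $x\in\wt P$, choose $g\in\pi^+$ with $gx_0$ within a fixed distance of $x$. Put $u(x)=q(g)$ and $h(x)=\alpha(g)$. These functions are coarsely Lipschitz on $\wt P$, because $q$ is a quasimorphism and $\alpha$ is a homomorphism. Conjugation by $F_0$ preserves $q$, and conjugation by $V_0$ sends $g$ to $gz^{\alpha(g)}$. So on $\wt P$ we have
\begin{equation}\label{relations}
u(F_0x)\approx u(x),\quad u(V_0x)\approx u(x)+h(x),\quad h(V_0x)\approx h(x),\quad u(z^jx)\approx u(x)+j.
\end{equation}
If $P=M$, we are done.

Otherwise, let $\Pi$ be a boundary plane of $\wt P$, and let $X_\Pi$ be the component of $\wt M-\wt P$ behind it. Since $\alpha$ kills peripheral elements, $h$ is constant on $\Pi$ up to a uniform error. Extend $h$ to $X_\Pi$ by this constant.

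To extend $u$, we define a coarse projection $\rho$ on $X_\Pi$. If $\wt Q_\Pi$ is hyperbolic, let $\rho:\wt Q_\Pi\to\Pi$ be nearest point projection to the horosphere. If $\wt Q_\Pi$ is Seifert, let $\rho$ be the fibration followed by nearest point projection to the boundary geodesic under $\Pi$. We then regard $\rho(x)$ as a fibre of $\wt Q_\Pi$ lying in $\Pi$. By Lemma \ref{quasi}(2), $u$ is constant on each such fibre up to a uniform error.

In both cases $\rho$ is coarsely Lipschitz, and it sends each of the other boundary planes of $\wt Q_\Pi$ to a set of uniformly bounded diameter. Extend $\rho$ by a constant behind each of these planes. Now put $u=u\circ\rho$ on $X_\Pi$. Then $u$ and $h$ are coarsely Lipschitz on all of $\wt M$.

It remains to see that $F_0$, $V_0$ and $z^j$ commute with $\rho$ up to a uniformly bounded error. This is clear for deck transformations. On $X_\Pi$, each of $F_0$ and $V_0$ is the composition of a deck transformation with the lift that fixes $\Pi$ pointwise. If $\wt Q_\Pi$ does not cover $P$, this lift is the identity on $\wt Q_\Pi$. If $\wt Q_\Pi$ covers $P$, the lift covers a quasi-isometry of the base that fixes the boundary geodesic under $\Pi$ pointwise. There are finitely many such maps up to conjugation by deck transformations, and quasi-isometries of hyperbolic spaces coarsely preserve nearest point projections. Finally, the lift permutes the other boundary planes of $\wt Q_\Pi$ together with the regions behind them.

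It follows that \eqref{relations} holds on each $X_\Pi$. For example,
\[
u(V_0x)\approx u(V_0\rho(x))\approx u(\rho(x))+h(\rho(x))\approx u(x)+h(x).
\]
So the four quantities \eqref{four} are bounded on $\wt M$.
\end{proof}

\end{document}
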